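\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{rem}[teor]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{{\sf E}}
\newcommand{\PP}{{\sf P}}
\newcommand{\TAP}{{\rm TAP}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\bH}{{\boldsymbol H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\esd}{esd}

\begin{document}

\title[Marginal stability and susceptibility in the SK model]{On the marginal stability and the susceptibility of pure states in the SK model}
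\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hessian of the Thouless-Anderson-Palmer (TAP) free energy of the Sherrington-Kirkpatrick model at every temperature and external field. On the de Almeida-Thouless line and in the whole spin glass phase, we prove that its largest eigenvalue converges to zero, uniformly over all approximate maximizers in the TAP variational principle. Thus the equilibrium states have massless modes but no unstable direction, as predicted by Bray and Moore in 1979. We then prove, again in the whole phase diagram, that the spin covariance matrix of every pure state is the inverse of the negative TAP Hessian, in the sense of the normalized trace norm. This identifies the limiting spectral distribution of the covariance matrix. In the spin glass phase it has a tail of order $x^{-3/2}$ with an explicit constant, and the spin glass susceptibility diverges inside each pure state.
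\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(g_{ij})_{i,j\ge1}$ be independent standard Gaussians, and let $W$ be the $N\times N$ matrix with entries $W_{ij}=(g_{ij}+g_{ji})/\sqrt{2N}$. The Sherrington-Kirkpatrick (SK) model at inverse temperature $\beta>0$ and external field $h\in\R$ has the Hamiltonian
\begin{equation}
H_N(\sigma):=\frac\beta2\,\sigma^TW\sigma+h\sum_{i=1}^N\sigma_i,\qquad \sigma\in\Sigma_N:=\{-1,1\}^N.
\end{equation}
Its partition function and Gibbs measure are
\begin{equation}
Z_N:=2^{-N}\sum_\sigma \rme^{H_N(\sigma)},\qquad G_N(\sigma):=2^{-N}Z_N^{-1}\rme^{H_N(\sigma)}.
\end{equation}
The free energy $N^{-1}\log Z_N$ converges almost surely to a constant $f=f(\beta,h)$, which is given by the Parisi formula \cite{Guerra,Talagrand,Panchenko}. We write $\mu$ for the Parisi measure and
\[
q:=\max\supp\mu .
\]
For $h\neq0$, let $q_{\rm RS}$ be the solution of $q_{\rm RS}=\EE\tanh^2(h+\beta\sqrt{q_{\rm RS}}Z)$, where $Z$ is a standard Gaussian. For $h=0$, put $q_{\rm RS}=0$. The de Almeida-Thouless (AT) condition \cite{AT} reads
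\begin{equation}\label{e:AT}
\beta^2\,\EE\cosh^{-4}(h+\beta\sqrt{q_{\rm RS}}Z)\le1 .
\end{equation}
Toninelli \cite{Toninelli} showed that it is necessary for replica symmetry. The shape of $\mu$ on both sides of the AT line was determined in three recent preprints of Lopatto.

\begin{teor}[\cite{LopAT,Lop0,Loph}]\label{t:Lop}
If \eqref{e:AT} holds, then $\mu=\delta_{q_{\rm RS}}$. Otherwise, the support of $\mu$ is an interval of positive length.
\end{teor}

We call the region in which \eqref{e:AT} fails the spin glass phase. For $x,y\in\R^N$, let $\langle x,y\rangle:=N^{-1}\sum_ix_iy_i$, $\|x\|^2:=\langle x,x\rangle$ and $x\otimes y:=N^{-1}xy^T$. Thouless, Anderson and Palmer \cite{TAP} proposed to describe the states of the model by the functional
\begin{equation}\label{e:TAP}
\TAP_N(m):=\frac\beta2\,m^TWm+h\sum_{i=1}^Nm_i+\frac{\beta^2N}4\big(1-\|m\|^2\big)^2-\sum_{i=1}^NI(m_i)
\end{equation}
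on $[-1,1]^N$, where $I(x)=\frac{1+x}2\log(1+x)+\frac{1-x}2\log(1-x)$. We abbreviate $T:=N^{-1}\TAP_N$. Chen and Panchenko \cite{CP} proved the variational principle
\begin{equation}\label{e:CP}
f=\lim_{\epsilon\downarrow0}\lim_{N\to\infty}\E\max\big\{T(m):\ \big|\|m\|^2-q\big|\le\epsilon\big\}.
\end{equation}
For $m\in(-1,1)^N$, the Hessian of $\TAP_N$ is
\begin{equation}\label{e:H}
\bH(m)=A(m)-\Lambda(m)^{-1},
\end{equation}
where
\[
A(m):=\beta W-\beta^2(1-\|m\|^2)+2\beta^2\,m\otimes m,\qquad \Lambda(m):=\diag(1-m_i^2).
\]
Here scalars stand for multiples of the identity matrix. The diagonal of $W$ is often omitted from \eqref{e:TAP}, which is immaterial since $\max_i|W_{ii}|\to0$. We denote the eigenvalues of a symmetric matrix by $\lambda_1\ge\lambda_2\ge\dots$, and its empirical spectral distribution by $\esd(\cdot)$.

The physics literature makes two predictions about this matrix \cite{TAP,BM,Plefka}. The first is that the equilibrium states in the spin glass phase are \emph{marginally stable}: the spectrum of $\bH$ reaches zero and does not go beyond it. The second is that $-\bH$ is the \emph{inverse susceptibility}, that is, the inverse of the spin covariance matrix of the state. We prove both.

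Our starting point is the work of Gufler, Schertzer and Schmidt \cite{GSS}. Under \eqref{e:AT}, they found the weak limit of the spectrum of $\bH$ at Bolthausen's iterates \cite{Bolthausen}, and showed that it touches zero precisely on the AT line. A weak limit does not see individual eigenvalues, and they also constructed magnetizations at which $\bH$ has a positive outlier. They asked whether concavity is lost near the maximizers in \eqref{e:CP}.

To formulate the answer, fix a realization of the disorder. We say that a sequence $m=m_N\in(-1,1)^N$ is \emph{maximizing} if
\begin{equation}\label{e:max}
\liminf_{N\to\infty}\|m\|^2\ge q\qquad\text{and}\qquad\liminf_{N\to\infty}T(m)\ge f .
\end{equation}
Throughout the paper, $N$ may run along a subsequence, and the dependence of $m$ on the disorder is arbitrary. A statement about all maximizing sequences is therefore a uniform statement about all approximate maximizers. Such sequences exist by \eqref{e:CP} and Gaussian concentration.

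Let $X_q$ be the cavity field of the Parisi solution, which is defined in \eqref{e:X} below. Under \eqref{e:AT}, it is distributed as $h+\beta\sqrt qZ$. We set
\begin{equation}\label{e:rho}
M:=\tanh X_q,\qquad w:=1-M^2,\qquad \rho:={\rm sc}_\beta\boxplus\mathcal L\big(-w^{-1}-\beta^2(1-q)\big),
\end{equation}
where ${\rm sc}_\beta$ is the semicircle law with variance $\beta^2$ and $\boxplus$ is the free additive convolution.

\begin{teor}\label{t:H}
Let $\beta>0$ and $h\in\R$. Almost surely, every maximizing sequence $m$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\|m\|^2\to q$, and the weak convergences $\frac1N\sum_i\delta_{m_i}\to\mathcal L(M)$ and $\esd(\bH(m))\to\rho$.
\item If \eqref{e:AT} holds with strict inequality, then $\limsup_N\lambda_1(\bH(m))\le-c_0$ for a constant $c_0=c_0(\beta,h)>0$.
\item On the AT line and in the whole spin glass phase,
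\begin{equation}\label{e:marginal}
\lim_{N\to\infty}\lambda_1(\bH(m))=0 .
\end{equation}
\end{enumerate}
\end{teor}

The main assertion is (iii). Results of the type (i), for the generalized TAP free energy without external field, were obtained by Pei \cite{Pei}. That paper identifies the empirical law of near-maximizers and, at upper deviations of the free energy, the bulk of their Hessian, which leaves room for $o(N)$ positive eigenvalues. To our knowledge, the largest eigenvalue has so far been controlled only in replica symmetric settings. Precursors of (ii) are due to Celentano, Fan and Mei \cite{CFM} and Celentano \cite{Celentano} for a planted model, and to Gayrard \cite{Gayrard} and Brennecke, Xu and Yau \cite{BXY} for the SK model. For magnetizations that are independent of the disorder, it is shown in \cite{GSS} that Plefka's second condition \cite{Plefka} decides whether there is a positive outlier. By Theorem~\ref{t:H}, no such additional condition is needed at the maximizers, anywhere in the phase diagram. This agrees with the view of Owen \cite{Owen}.

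Bolthausen's iteration does not converge in the spin glass phase, so we cannot condition on it. In Section~\ref{s:comp}, we instead differentiate Guerra's bound in a direction that couples $m$ to a test vector. The result is a Sudakov-Fernique inequality which holds at all approximate maximizers simultaneously. It plays the role that Celentano's inequality \cite{Celentano} plays for iterative algorithms. Theorem~\ref{t:H} is deduced from it in Section~\ref{s:pH}.

We turn to the second prediction. For a probability measure $\nu$ on $\Sigma_N$, let
\[
m_\nu:=\nu[\sigma],\qquad\chi_\nu:=\nu\big[(\sigma-m_\nu)(\sigma-m_\nu)^T\big]
\]
be its magnetization and its covariance matrix. We call $\nu=\nu_N$ a sequence of \emph{pure states} if $m_\nu\in(-1,1)^N$ and
\begin{equation}\label{e:pure}
\frac1N\KL(\nu\,|\,G_N)\to0,\qquad\nu^{\otimes2}\Big[\big(\langle\sigma^1,\sigma^2\rangle-q\big)^2\Big]\to0,
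\end{equation}
where $\KL$ is the relative entropy. The basic example is $G_N$ conditioned on a set of mass $\rme^{-o(N)}$ on which the overlap concentrates at $q$, see Remark~\ref{r:pure}. Let $\|\cdot\|_1$ be the trace norm, that is, the sum of the singular values. For a pure state, $\|\chi_\nu\|_1=N(1-q+o(1))$.

\begin{teor}\label{t:chi}
Let $\beta>0$ and $h\in\R$. There is a constant $K=K(\beta,h)$ such that the following holds almost surely. For every sequence of pure states $\nu$, the sequence $m=m_\nu$ is maximizing, and
\begin{equation}\label{e:inverse}
\lim_{N\to\infty}\frac1N\big\|\Lambda(m)\big(\bH(m)\chi_\nu+1\big)\big\|_1=0 .
\end{equation}
Moreover, for all $\eta\in(0,1]$,
\begin{equation}\label{e:resolvent}
\limsup_{N\to\infty}\frac1N\big\|\chi_\nu-\big(\eta-\bH(m)\big)^{-1}\big\|_1\le K\eta^{1/4}.
\end{equation}
\end{teor}

The parameter $\eta$ regularizes the inverse, which is singular by \eqref{e:marginal}. By duality, \eqref{e:resolvent} expresses the mean of $\langle\sigma,Q\sigma\rangle$ in a pure state through $W$ and $m$, for every matrix $Q$ of bounded operator norm, however $Q$ depends on the disorder. At high temperature, the relation between $\chi$ and $\bH^{-1}$ was proved in stronger norms by El Alaoui and Gaitonde \cite{EG} and by Brennecke, Schertzer, Xu and Yau \cite{BSXY} for $h=0$, $\beta<1$, and in \cite{BXY} for a part of the replica symmetric region with $h\ne0$. We are not aware of an earlier result of this kind under replica symmetry breaking. In that regime the covariance is unbounded:

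\begin{cor}\label{c:chi}
Almost surely, for every sequence of pure states, $\esd(\chi_\nu)$ converges weakly to the image $\hat\rho$ of $\rho$ under $x\mapsto-1/x$. If \eqref{e:AT} holds with strict inequality, then $\hat\rho$ has compact support. On the AT line and in the spin glass phase,
\begin{equation}\label{e:tail}
\hat\rho\big([x,\infty)\big)\sim\frac{2}{3\pi\beta^3\sqrt{\EE w^3}}\;x^{-3/2}\qquad\text{as }x\to\infty,
\end{equation}
and the spin glass susceptibility $\frac1N\sum_{i,j}(\chi_\nu)_{ij}^2$ tends to infinity.
\end{cor}

The exponent and the constant correspond to the eigenvalue density predicted by Bray and Moore \cite{BM}. Formally, \eqref{e:inverse} is the derivative of the TAP equations with respect to the external field. For pure states of generic models, these equations are known up to a vanishing error \cite{AJ,CT}, but this gives no control of the derivative of the error. In Section~\ref{s:channel}, we show that the equations persist when the state is observed through a weak Gaussian channel. Gaussian integration by parts then allows us to differentiate them, which is done in Section~\ref{s:pchi}.

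\begin{rem}\label{r:pure}
Aronow and Lopatto \cite{AL} proved that the overlap array of the SK model converges to that of the Ruelle cascade with parameter $\mu$, up to signs if $h=0$. Let $\sigma^0$ be a sample from $G_N$, and let $\nu$ be $G_N$ conditioned on $\{\sigma:\langle\sigma,\sigma^0\rangle\ge q-\epsilon\}$. In the cascade, this set has positive mass, and two samples from it have an overlap in $[q-\epsilon,q]$. Hence \eqref{e:pure} holds in probability if $\epsilon=\epsilon_N\to0$ slowly enough. As our theorems are uniform, their conclusions then hold in probability for the state that contains a typical Gibbs sample. The requirement $m_\nu\in(-1,1)^N$ can always be met by mixing $\nu$ with a vanishing amount of the uniform measure.
\end{rem}

\begin{rem}
Among the recent preprints cited above, the proofs use only Theorem~\ref{t:Lop}, and only through \eqref{e:dich}. Theorem~\ref{t:H}(i) and the identity \eqref{e:inverse} do not depend on it.
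\end{rem}

\section{The Parisi measure and its diffusion}\label{s:Parisi}

In what follows, $\E$ is the expectation over the disorder, while $\PP$ and $\EE$ refer to auxiliary random variables. The letter $K$ denotes constants that do not depend on $N$, and $\|\cdot\|_{\rm F}$, $\|\cdot\|_{\rm op}$ are the Frobenius and the operator norm. We work on the almost sure event on which $N^{-1}\log Z_N\to f$ and $\|W\|_{\rm op}\le3$ for large $N$. By symmetry, we assume $h\ge0$.

Let $\zeta(r):=\mu([0,r])$, and let $\Phi$ solve
\[
\partial_r\Phi+\frac{\beta^2}2\big(\Phi_{xx}+\zeta(r)\Phi_x^2\big)=0,\qquad\Phi(1,x)=\log\cosh x .
\]
The Parisi formula states that
\begin{equation}\label{e:Parisi}
f=\Phi(0,h)-\frac{\beta^2}2\int_0^1r\zeta(r)\,\rmd r .
\end{equation}
With a standard Brownian motion $B$, the diffusion of Auffinger and Chen \cite{AC2} is given by
\begin{equation}\label{e:X}
\rmd X_r=\beta^2\zeta(r)\Phi_x(r,X_r)\,\rmd r+\beta\,\rmd B_r,\qquad X_0=h .
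\end{equation}
We use the following standard facts \cite{AC1,AC2,JT}. The function $\Phi(r,\cdot)$ is even and convex. The derivatives $\Phi_x$ and $\Phi_{xx}$ are continuous and bounded by $1$ in absolute value. If $\zeta$ is approximated in $L^1$ by other distribution functions, then the corresponding $\Phi$ and $\Phi_x$ converge uniformly. The function
\[
\Gamma(r):=\EE\,\Phi_x(r,X_r)^2
\]
has the derivative $\Gamma'(r)=\beta^2\EE\,\Phi_{xx}(r,X_r)^2$. By \cite[Proposition 1]{Chen},
\begin{equation}\label{e:opt}
\Gamma(r)=r\quad\text{and}\quad\Gamma'(r)\le1\qquad\text{for all }r\in\supp\mu .
\end{equation}
For $s\ge q$, we have $\Phi(s,x)=\log\cosh x+\beta^2(1-s)/2$. Therefore $q<1$ and
\begin{equation}\label{e:Delta}
\EE w=1-q,\qquad\Delta:=1-\beta^2\EE w^2\ge0 .
\end{equation}
If $\supp\mu$ is an interval of positive length, then \eqref{e:opt} forces $\Gamma'(q)=1$. So Theorem~\ref{t:Lop} yields the dichotomy
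\begin{equation}\label{e:dich}
\begin{aligned}
&\Delta>0\text{ and }\mu=\delta_q&&\text{if \eqref{e:AT} holds with strict inequality},\\
&\Delta=0&&\text{otherwise}.
\end{aligned}
\end{equation}

By It\^o's formula, the Girsanov exponent of \eqref{e:X} is $\int\zeta(r)\,\rmd\Phi(r,X_r)$. Hence, for $s\in[q,1]$, the law of $(X_r)_{r\le s}$ has the density
\begin{equation}\label{e:Girsanov}
\exp\Big(\Phi(s,X_s)-\int\Phi(r,X_r)\,\mu(\rmd r)\Big)
\end{equation}
with respect to the law of $h+\beta B$.

The next lemma will exclude maximizers with $\|m\|^2>q$. For a point mass $\mu$, it is closely related to the main result of \cite{LopAT}. The two comparisons with Brownian motion in its proof are borrowed from \cite{Loph}.

\begin{lem}\label{l:Gamma}
We have $\Gamma(s)<s$ for all $s\in(q,1]$.
\end{lem}

\begin{proof}
Let $\varphi:=\cosh^{-2}$, so that $\varphi''=\varphi(4-6\varphi)$. For $s>q$, we have $\rmd\tanh X_s=\beta\varphi(X_s)\,\rmd B_s$, and It\^o's formula gives
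\[
\Gamma'(s)=\beta^2\EE\varphi(X_s)^2,\qquad\Gamma''(s)=\beta^4\EE\big[\varphi(X_s)\varphi''(X_s)\big].
\]
By \eqref{e:opt}, it suffices to show that $\Gamma'<1$ on $(q,1)$.

Suppose first that $h\le\beta^2q$. Let $s>q$, $\tau:=\beta^2s$ and $U:=|h+\beta B|$. By \eqref{e:Girsanov}, the density of $|X_s|$ at $x>0$ is proportional to
\[
\cosh(x)\cosh(hx/\tau)\,\rme^{-x^2/(2\tau)}\;\EE\Big[\exp\Big(-\int\Phi(r,U_r)\,\mu(\rmd r)\Big)\,\Big|\,U_s=x\Big].
\]
The transition densities of $U$ have the form $a(x)b(x')\cosh(xx'/\theta)$ with $\theta>0$, so they are totally positive of order two on $[0,\infty)^2$. Consequently, the finite-dimensional distributions of $U$ given $U_s=x$ increase stochastically in $x$, see \cite{KR}. Since $\Phi(r,\cdot)$ increases on $[0,\infty)$, the conditional expectation is non-increasing in $x$. As $h/\tau\le1$, the density of $|X_s|$ therefore equals $\phi/\varphi$ for a strictly decreasing function $\phi$. On $[0,\infty)$, the function $\varphi''$ is first negative and then positive, and its integral is zero. Thus $\Gamma''(s)=\beta^4\int_0^\infty\phi\varphi''<0$, and we conclude with $\Gamma'(q)\le1$.

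Now suppose that $h>\tau:=\beta^2q$. Then $q>0$, because $\Gamma(q)=q$ and $h>0$. The function $x\mapsto\EE\varphi(x+\beta B_{q-r})$ is even and non-increasing in $|x|$, and the drift in \eqref{e:X} has the sign of $X_r$. Evaluated at $X_r$, this function is therefore a supermartingale in $r\le q$. We obtain
\[
1-q=\EE\varphi(X_q)\le\EE\varphi(h+\sqrt\tau Z)\le\EE\varphi(\tau+\sqrt\tau Z)\le\frac1{1+\tau}.
\]
For the last step, note that $\EE\varphi(\tau+\sqrt\tau Z)$ is the minimal mean square error for estimating a uniform sign $\xi$ from $\sqrt\tau\xi+Z$, while $1/(1+\tau)$ is the error of the best linear estimator. Rearranging gives $\beta^2(1-q)\le1$. Hence, for $s>q$,
\[
\Gamma'(s)<\beta^2\EE\varphi(X_s)=\beta^2(1-\Gamma(s))\le\beta^2(1-q)\le1 .\qedhere
\]
\end{proof}

\section{Gaussian orthogonal ensemble and free convolution}\label{s:GOE}

The bulk of the spectrum is insensitive to the dependence between $W$ and the diagonal part of \eqref{e:H}.

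\begin{lem}\label{l:esd}
Almost surely, for every sequence of real diagonal matrices $D=D_N$ such that $\esd(D)$ converges weakly to a probability measure $\varrho$, we have $\esd(\beta W+D)\to{\rm sc}_\beta\boxplus\varrho$ weakly.
\end{lem}

\begin{proof}
For a deterministic sequence $D$, this is Pastur's theorem \cite{Pastur}, and the expected spectral distributions converge as well. If $\phi$ is bounded and Lipschitz, then $N^{-1}\Tr\phi(\beta W+D)$ is a Lipschitz function of $(g_{ij})$ with constant $K/N$, by the Hoffman-Wielandt inequality. So it deviates from its mean by more than $\epsilon$ with probability at most $2\rme^{-\epsilon^2N^2/K}$. A union bound and the Borel-Cantelli lemma give the assertion simultaneously for all sequences $D$ with entries in a fixed finite set of rationals. A general sequence differs from such a sequence by a matrix of small norm plus a matrix whose rank is a small fraction of $N$. Both perturbations are small in the L\'evy distance, and the free convolution is weakly continuous.
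\end{proof}

To describe $\rho$, we define for $u\in\mathbb C\setminus(-\infty,-1]$
\begin{equation}\label{e:Theta}
w_u:=\frac w{1+uw},\qquad\Theta(u):=u+\beta^2\EE(w_u-w)=\Delta u+\beta^2u^2\,\EE\frac{w^3}{1+uw}.
\end{equation}

\begin{lem}\label{l:rho}
The measure $\rho$ has a density, which vanishes on $[0,\infty)$. For $\eta\in(0,1]$,
\begin{equation}\label{e:sumrule}
0\le1-q-\int\frac{\rho(\rmd x)}{\eta-x}\le K\sqrt\eta .
\end{equation}
If $\Delta=0$, then the density at $-x$ is asymptotic to $\sqrt x\big/\big(\pi\beta^3\sqrt{\EE w^3}\big)$ as $x\downarrow0$.
\end{lem}

\begin{proof}
For $a\in\R$, let $b(a):=\inf\{b>0:\beta^2\EE|w_{a+ib}|^2\le1\}$. The results of Biane \cite{Biane} on the free convolution with a semicircle law say the following. The function $b$ is continuous, and $a\mapsto\Theta(a+ib(a))$ is an increasing homeomorphism of $\R$. The measure $\rho$ has the density $b(a)/(\pi\beta^2)$ at the point $\Theta(a+ib(a))$. Finally, $\int(\Theta(u)-x)^{-1}\rho(\rmd x)=\EE w_u$ for all $u$ above the graph of $b$.

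By \eqref{e:Delta}, we have $b(a)=0$ for $a\ge0$. As $\Theta(0)=0$, the first claim follows. Next, write $\eta=\Theta(u)$ with $u>0$. By continuity, the middle term in \eqref{e:sumrule} equals $\EE(w-w_u)\in[0,u]$. Moreover, $\eta\ge\beta^2u^2\EE w^3/(1+u)$ implies $u\le K\sqrt\eta$.

If $\Delta=0$, let $a\uparrow0$ and $u=a+ib(a)$. Then $u\to0$, and the negative number $-x:=\Theta(u)$ equals $\beta^2u^2\EE w^3\,(1+o(1))$. Hence $x\sim\beta^2b(a)^2\,\EE w^3$, which is the last claim.
\end{proof}

\section{Gaussian comparison at the maximizers}\label{s:comp}

Let $s\in[q,1]$, and let $c$ be a step function on $[0,s]$ with $\int_0^sc^2\le1$. With standard Gaussians $Z,Z'$ that are independent of each other and of $X$, we set
\begin{equation}\label{e:Y}
C(r):=\int_0^rc,\qquad Y:=\int_0^sc(r)\,\rmd X_r+\beta\Big(1-\int_0^sc^2\Big)^{1/2}Z .
\end{equation}
For $\delta>0$, let $\mathcal S_\delta$ be the set of $(m,v)\in(-1,1)^N\times\R^N$ for which there are $\hat m,\hat v\in\R^N$ with
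\begin{equation}\label{e:hat}
\|\hat m\|^2=s,\quad\|\hat v\|=1,\quad\langle\hat m,\hat v\rangle=C(s),\quad\|m-\hat m\|^2+\|v-\hat v\|^2\le\delta^2 .
\end{equation}
Given $t\ge0$, $\epsilon\in[0,1]$ and a continuous function $\psi$ on $(-1,1)\times\R$ that is bounded from above, we consider
\[
L_N:=\frac1N\log\int\exp\sup_{(m,v)\in\mathcal S_\delta}\Big\{\TAP_N(m)+\sqrt t\,y^Tm+\frac{\epsilon\beta}2v^TWv+\sum_i\psi(m_i,v_i)\Big\}\,\gamma(\rmd y),
\]
where $\gamma$ is the standard Gaussian measure on $\R^N$. Its one-site counterpart is
\[
\Psi:=\sup_{(m,v)\in(-1,1)\times\R}\big\{(X_s+\sqrt tZ')m-I(m)+\epsilon Yv+\psi(m,v)\big\}-\log\cosh X_s .
\]
The following is a version of Guerra's bound \cite{Guerra}, in the form of Aizenman, Sims and Starr \cite{ASS}. Its unperturbed case corresponds to the upper bound in \cite{CP}.

\begin{prop}\label{p:Guerra}
Assume that $\Psi$, as a function of $(X_s,Y,Z')$, is continuous and at most a constant times $1+|Z'|$ plus $Y^2/(8\beta^2)$. If $\delta\le\min\{1,(4\beta)^{-2}\}$, then almost surely
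\begin{equation}\label{e:Guerra}
\limsup_{N\to\infty}L_N\le f-\frac{\epsilon\beta^2}2\int_0^s\zeta\,\rmd(C^2)+\log\EE\exp\Big(\Psi+\delta(X_s-h)^2+\delta Y^2\Big)+K\delta,
\end{equation}
where $K$ depends only on $\beta$.
\end{prop}

\begin{proof}
Let $\hat L_N$ be obtained from $L_N$ by replacing $(m,v)$ with $(\hat m,\hat v)$ in the two terms that contain $W$, replacing $(1-\|m\|^2)^2$ with $(1-s)^2$, and taking the supremum over all quadruples that satisfy \eqref{e:hat}. Then $L_N\le\hat L_N+K\delta$ when $\|W\|_{\rm op}\le3$. As $\hat L_N$ is a Lipschitz function of $(g_{ij})$ with constant $K/\sqrt N$, it is enough to bound $\E\hat L_N$.

\emph{Comparison.} Choose $0=r_0<\dots<r_k=s$ such that $c$ is constant between these points, and choose $0<\zeta_1<\dots<\zeta_{k+1}<1$. Let $\tilde\zeta$ be equal to $\zeta_j$ on $[r_{j-1},r_j)$ for $j\le k$, and to $1$ on $[s,1]$. The matrices
\[
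S_j:=\begin{pmatrix}r_j&\sqrt\epsilon\,C(r_j)\\ \sqrt\epsilon\,C(r_j)&\epsilon\int_0^{r_j}c^2\end{pmatrix}\quad(0\le j\le k),\qquad
S_{k+1}:=\begin{pmatrix}s&\sqrt\epsilon\,C(s)\\ \sqrt\epsilon\,C(s)&\epsilon\end{pmatrix}
\]
have positive semidefinite increments. The matrix $x:=(\hat m,\sqrt\epsilon\,\hat v)\in\R^{N\times2}$ satisfies $x^Tx=NS_{k+1}$.

Let $(p_\alpha)_{\alpha\in\N^{k+1}}$ be the weights of a Ruelle cascade with parameters $\zeta_1,\dots,\zeta_{k+1}$, and let $\alpha\wedge\alpha'$ be the length of the common initial segment of $\alpha$ and $\alpha'$. We take two further independent centered Gaussian fields. The field $z(\alpha)\in\R^{N\times2}$ has independent rows with covariance $\beta^2S_{\alpha\wedge\alpha'}$. The field $\xi(\alpha)\in\R$ has covariance $\frac{\beta^2N}2\|S_{\alpha\wedge\alpha'}\|_{\rm F}^2$. Put
\[
V_1(x,\alpha):=\frac\beta2\Tr x^TWx+\xi(\alpha),\qquad V_0(x,\alpha):=\Tr x^Tz(\alpha).
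\]
The covariance of $V_1$ exceeds that of $V_0$ by
\[
\frac{\beta^2N}2\big\|N^{-1}x^Tx'-S_{\alpha\wedge\alpha'}\big\|_{\rm F}^2,
\]
which is nonnegative and vanishes for $(x,\alpha)=(x',\alpha')$. Let $U(x,y)$ be the supremum, over the $(m,v)$ that are admissible for $x$, of the terms in $\hat L_N$ that do not contain $W$. Consider
\[
\mathcal F(V):=\log\sum_\alpha p_\alpha\int\exp\sup_x\{V(x,\alpha)+U(x,y)\}\,\gamma(\rmd y).
\]
Restrict $x$ and $\alpha$ to finite sets, and replace $\sup_x$ by $b^{-1}\log\sum_x\exp b(\cdot)$ with $b\ge1$. Then all mixed second derivatives of $\mathcal F$ in distinct variables $V(x,\alpha)$ are nonpositive. Gaussian interpolation thus gives $\E\mathcal F(V_1)\le\E\mathcal F(V_0)$, where $\E$ now also integrates the cascade and the new fields. We let $b\to\infty$ and let the finite sets increase to dense ones, so the inequality holds for $\mathcal F$ itself.

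\emph{Evaluation.} For a function $F=F_{k+1}$ of independent variables attached to the $k+1$ levels, define $F_{j-1}:=\zeta_j^{-1}\log\EE_j\rme^{\zeta_jF_j}$, where $\EE_j$ integrates level $j$, and put $\mathcal R[F]:=F_0$. Then $\E\log\sum_\alpha p_\alpha\rme^{F(\alpha)}=\mathcal R[F]$, see \cite[Theorem 2.9]{Panchenko}. Hence
\begin{align*}
\frac1N\E\mathcal F(V_1)&=\E\hat L_N+\frac{\beta^2}4\sum_{j=1}^{k+1}\zeta_j\big(\|S_j\|_{\rm F}^2-\|S_{j-1}\|_{\rm F}^2\big)\\
&\ge\E\hat L_N+\frac{\beta^2}2\int_0^sr\tilde\zeta(r)\,\rmd r+\frac{\epsilon\beta^2}2\int_0^s\tilde\zeta\,\rmd(C^2).
\end{align*}
In $V_0$, we replace $(\hat m,\hat v)$ by $(m,v)$, at a cost of at most $\delta\|z(\alpha)\|_{\rm F}^2+\delta N$. Then we drop the constraints, and the expression factorizes over the sites. A row of $z(\alpha)$ can be realized as $(X_s-h,\sqrt\epsilon\,Y)$, with $X$ replaced by $h+\beta B$ in \eqref{e:Y} and with $Z$ attached to the last level. In this notation,
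\[
\frac1N\E\mathcal F(V_0)\le\mathcal R[F+F']+\frac{\beta^2}4(1-s)^2+\delta,
\]
where $F:=\log\cosh X_s$ and $F':=\log\EE_{Z'}\rme^\Psi+\delta(X_s-h)^2+\delta Y^2$.

Let $\tilde\EE_j$ be $\EE_j$ with the weight $\rme^{\zeta_j(F_j-F_{j-1})}$. The differences $D_j:=(F+F')_j-F_j$ satisfy
\[
D_{j-1}=\zeta_j^{-1}\log\tilde\EE_j\rme^{\zeta_jD_j}\le\log\tilde\EE_j\rme^{D_j}
\]
by Jensen's inequality. Therefore $\mathcal R[F+F']\le\mathcal R[F]+\log\tilde\EE\rme^{F'}$, where $\tilde\EE:=\tilde\EE_1\cdots\tilde\EE_{k+1}$. Let $\tilde\Phi$ be the solution of the Parisi equation for $\tilde\zeta$. By the Cole-Hopf transformation, $\mathcal R[F]=\tilde\Phi(0,h)-\beta^2(1-s)/2$. By Girsanov's theorem, the process $(X_{r_j})_j$ is distributed under $\tilde\EE$ as the diffusion \eqref{e:X} for $\tilde\zeta$, and $Z$ remains an independent standard Gaussian.

Finally, let $\tilde\zeta\to\zeta$ in $L^1$, which is possible because $s\ge q$. We drive all diffusions by the same Brownian motion. Then $(X_s,Y)$ converges almost surely, and each component differs by a bounded amount from a fixed Gaussian of variance at most $\beta^2$. So $\tilde\EE\rme^{F'}$ converges to the expectation in \eqref{e:Guerra} by dominated convergence. Since $\frac12(1-s)-\frac14(1-s)^2=\frac12\int_s^1r\,\rmd r$, the claim follows from \eqref{e:Parisi}.
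\end{proof}

Without perturbation, the bound \eqref{e:Guerra} is attained. Its derivatives therefore give information about the maximizers.

\begin{lem}\label{l:cons}
Almost surely, the following statements hold.
\begin{enumerate}[label=(\alph*)]
\item For every rational $t>0$,
\[
\limsup_{N\to\infty}\frac1N\log\int\exp\max_{m\in[-1,1]^N,\ \|m\|^2\ge q}\big\{\TAP_N(m)+\sqrt t\,y^Tm\big\}\,\gamma(\rmd y)\le f+\frac t2 .
\]
\item If $m\in[-1,1]^N$ satisfies \eqref{e:max}, then $T(m)\to f$, $\|m\|^2\to q$, and $\frac1N\sum_i\delta_{m_i}\to\mathcal L(M)$ weakly.
\item Let $q>0$, let $m$ be maximizing, and let $\|v\|=1$ and $\langle m,v\rangle\to a$. Let $c$ be as in \eqref{e:Y}, with $s=q$ and $C(q)=a$. Then, for all $u>-1$ and $\kappa\in\R$,
\[
\limsup_{N\to\infty}\langle v,\bH(m)v\rangle\le\mathcal B(u,\kappa,c),
\]
where
\begin{multline}\label{e:B}
\mathcal B(u,\kappa,c):=u-\beta^2(1-q)+\EE\big[w_u(Y+\beta^2\kappa M)^2\big]\\
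+\beta^2\Big(a^2-2\kappa a+\int C^2\,\rmd\mu\Big).
\end{multline}
\end{enumerate}
\end{lem}

\begin{proof}
We use three families of parameters below. We work on the event on which \eqref{e:Guerra} holds for a countable dense subset of each family and all small rational $\delta$. By polar decomposition, a pair of vectors whose Gram matrix is close to a given positive semidefinite matrix is close to a pair that has exactly this Gram matrix. Also, within each family, the right-hand side of \eqref{e:Guerra} is continuous in the parameters and in $\delta\ge0$. So, for a sequence $(m,v)$ with $\|m\|^2\to s$, $\|v\|=1$ and $\langle m,v\rangle\to C(s)$, we may use the right-hand side with $\delta=0$ and arbitrary parameters from the family. In (a) and (b), we take $\epsilon=0$ and $c=0$, and $v$ is any unit vector orthogonal to $m$.

(a) For $\psi=0$, we have $\EE\rme^\Psi=\EE[\cosh(X_s+\sqrt tZ')/\cosh X_s]=\rme^{t/2}$. For fixed $\delta$, finitely many values of $s$ cover all $m$ with $\|m\|^2\ge q$. We bound the exponential of the maximum by the sum over these values and let $\delta\to0$.

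(b) Passing to a subsequence, we assume that $\|m\|^2\to s\in[q,1]$. By continuity of $T$, we may also assume that $m\in(-1,1)^N$. Let $t=0$ and $\psi(m,v)=\theta\phi(m)$, where $\theta\ge0$ and $\phi$ is continuous on $[-1,1]$. Then
\[
\limsup_N\Big(T(m)+\frac\theta N\sum_i\phi(m_i)\Big)\le f+\log\EE\rme^\Psi .
\]
The choice $\theta=0$ shows that $T(m)\to f$. The function $m\mapsto xm-I(m)$ attains its maximum $\log\cosh x$ only at $\tanh x$. Hence $\Psi/\theta\to\phi(\tanh X_s)$ boundedly as $\theta\downarrow0$. Using $\phi$ and $-\phi$, we obtain $\frac1N\sum_i\phi(m_i)\to\EE\phi(\tanh X_s)$. For $\phi(m)=m^2$, this says that $s=\Gamma(s)$. So $s=q$ by Lemma~\ref{l:Gamma}.

(c) Let $t=0$, let $\epsilon>0$ be small, and let
\[
\psi(m,v)=\frac\epsilon2\Big(2\beta^2\kappa\,mv-\Big(u+\frac1{1-m^2}\Big)v^2\Big).
\]
Maximizing over $v$ yields
\[
\Psi=\sup_m\Big\{X_qm-I(m)+\frac\epsilon2\,\frac{(1-m^2)(Y+\beta^2\kappa m)^2}{1+u(1-m^2)}\Big\}-\log\cosh X_q .
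\]
Thus $0\le\Psi\le K\epsilon(1+Y^2)$, and $2\Psi/\epsilon\to w_u(Y+\beta^2\kappa M)^2$ as $\epsilon\downarrow0$. We insert $(m,v)$ into $L_N$, use $T(m)\to f$, divide by $\epsilon/2$ and let $\epsilon\downarrow0$. Dominated convergence gives
\begin{multline*}
\limsup_N\big\langle v,(\beta W-\Lambda(m)^{-1})v\big\rangle-u+2\beta^2\kappa a\\
\le\EE\big[w_u(Y+\beta^2\kappa M)^2\big]-\beta^2\int_0^q\zeta\,\rmd(C^2).
\end{multline*}
The claim follows from \eqref{e:H} and $\int_0^q\zeta\,\rmd(C^2)=a^2-\int C^2\,\rmd\mu$.
\end{proof}

\section{Proof of Theorem~\ref{t:H}}\label{s:pH}

At $u=0$, the bound \eqref{e:B} simplifies considerably. For $r\le q$, we write
\[
M_r:=\Phi_x(r,X_r),\qquad\Delta_r:=1-\beta^2\EE\big[w\,\Phi_{xx}(r,X_r)\big],
\]
so that $M_q=M$ and $\Delta_q=\Delta$.

\begin{lem}\label{l:identity}
In the setting of Lemma~\ref{l:cons}(c), let $P:=(\kappa-a)M-\int C(r)M_r\,\mu(\rmd r)$. Then
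\begin{equation}\label{e:identity}
\beta^{-2}\mathcal B(0,\kappa,c)=\beta^2\EE[wP^2]-(2\kappa a-a^2)\Delta+\int C(r)^2\Delta_r\,\mu(\rmd r).
\end{equation}
\end{lem}

\begin{proof}
For a functional $F$ of $(X_r)_{r\le q}$, let $\mathcal DF:=\frac{\rmd}{\rmd\theta}F(X+\theta C)|_{\theta=0}$. With $J:=\int_0^qc\,\rmd X+\beta^2\kappa M$, we have
\[
\mathcal DM=aw,\qquad\mathcal Dw=-2aMw,\qquad\mathcal DJ=\int_0^qc^2+\beta^2\kappa aw,
\]
\[
\mathcal DP=(\kappa-a)aw-\int C(r)^2\Phi_{xx}(r,X_r)\,\mu(\rmd r).
\]
Applying $\mathcal D$ to the exponent in \eqref{e:Girsanov} with $s=q$ gives $aM-\int C(r)M_r\,\mu(\rmd r)$. Gaussian integration by parts under the law of $h+\beta B$ thus yields
\[
\EE[wFJ]=\beta^2\,\EE\big[w\,\mathcal DF+wFP\big].
\]
We use this first with $F=J$ and then with $F=P$. The result is
\begin{align*}
\EE[wJ^2]&=\beta^2\EE[w\,\mathcal DJ]+\beta^4\EE\big[w\,\mathcal DP+wP^2\big]\\
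&=\beta^2(1-q)\int_0^qc^2+\beta^4\EE[wP^2]\\
&\qquad+\beta^2(2\kappa a-a^2)(1-\Delta)-\beta^2\int C(r)^2(1-\Delta_r)\,\mu(\rmd r).
\end{align*}
As $Z$ is independent of $X$,
\[
\EE\big[w(Y+\beta^2\kappa M)^2\big]=\EE[wJ^2]+\beta^2(1-q)\Big(1-\int_0^qc^2\Big).
\]
Inserting the last two displays into \eqref{e:B} gives \eqref{e:identity}.
\end{proof}

When $\Delta=0$, the right-hand side of \eqref{e:identity} can be made much smaller than $a^2$ by letting $C$ vanish outside a short interval to the left of $q$. The constraint $\int c^2\le1$ permits this only for small $a$. We reduce to small $a$ by mixing a hypothetical outlier with a vector from the edge of the bulk.

\begin{proof}[Proof of Theorem~\ref{t:H}]
The first two claims in (i) are contained in Lemma~\ref{l:cons}(b). The third follows from Lemma~\ref{l:esd}, because $|M|<1$ almost surely and $m\otimes m$ has rank at most one. If $\Delta=0$, then $\rho$ charges every neighborhood of $0$ by Lemma~\ref{l:rho}. Hence
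\begin{equation}\label{e:l3}
\liminf_{N\to\infty}\lambda_3(\bH(m))\ge0\qquad\text{if }\Delta=0 .
\end{equation}

If $q=0$, then $h=0$ and $\beta\le1$ by \eqref{e:Delta}. In this case, $\Lambda(m)^{-1}\ge1$, $\|m\|\to0$ and $\lambda_1(W)\to2$ imply $\limsup_N\lambda_1(\bH(m))\le-(1-\beta)^2$. Together with \eqref{e:l3}, this proves (ii) and (iii). From now on, let $q>0$.

(ii) By \eqref{e:dich}, we have $\mu=\delta_q$ and $\Delta>0$. Let $v$ be a unit eigenvector for $\lambda_1(\bH(m))$, and pass to a subsequence along which $\langle m,v\rangle\to a$. Then $a^2\le q$, so the constant function $c=a/q$ is admissible. For $\kappa=2a$, the definitions \eqref{e:Theta} and \eqref{e:B} give
\[
\mathcal B(u,2a,c)=\Theta(u)+a^2b(u),
\]
with a continuous function $b$ that does not depend on $a$. Here $P=0$, so $b(0)=-2\beta^2\Delta<0$ by Lemma~\ref{l:identity}. As $\Theta(0)=0$ and $\Theta'(0)=\Delta>0$, there is $u<0$ with $\Theta(u)<0$ and $b(u)<0$. The claim follows with $c_0=-\Theta(u)$.

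(iii) By \eqref{e:dich}, we have $\Delta=0$. In view of \eqref{e:l3}, we only have to exclude that $\lambda_1(\bH(m))\ge\lambda>0$ along a subsequence. Suppose that this happens. Let $v_1$ be a unit eigenvector for $\lambda_1(\bH(m))$. In the span of the second and the third eigenvector, choose a unit vector $v_2$ that is orthogonal to $m$. For $\theta\in(0,q)$, consider the unit vector $v:=\sqrt\theta\,v_1+\sqrt{1-\theta}\,v_2$. By \eqref{e:l3},
\begin{equation}\label{e:lower}
\liminf_N\langle v,\bH(m)v\rangle\ge\theta\lambda .
\end{equation}
Along a further subsequence, $\langle m,v\rangle\to a$ with $a^2\le\theta$. We choose
\[
c:=\frac a\theta\,1_{[q-\theta,q]},\qquad\kappa:=a+\int C\,\rmd\mu .
\]
Then $\int c^2=a^2/\theta\le1$ and $|C|\le\sqrt\theta\,1_{[q-\theta,q]}$, and we have $P=\int C(r)(M-M_r)\,\mu(\rmd r)$. Lemmas~\ref{l:cons}(c) and~\ref{l:identity} now give
\[
\limsup_N\langle v,\bH(m)v\rangle\le\theta\,\Big(\beta^4\sup_{q-\theta\le r\le q}\EE(M-M_r)^2+\beta^2\sup_{q-\theta\le r\le q}|\Delta_r|\Big).
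\]
Both $\EE(M-M_r)^2$ and $\Delta_r$ are continuous in $r$ and vanish at $r=q$. For small $\theta$, this contradicts \eqref{e:lower}.
\end{proof}

\section{TAP equations along a Gaussian channel}\label{s:channel}

For a probability measure $\nu$ on $\Sigma_N$, let
\begin{equation}\label{e:F}
F(\nu):=\frac1N\big(\nu[H_N]-\KL(\nu\,|\,{\rm unif})\big)=\frac1N\big(\log Z_N-\KL(\nu\,|\,G_N)\big).
\end{equation}
We repeatedly use the entropy inequality
\begin{equation}\label{e:DV}
\nu[\phi]\le\KL(\nu\,|\,\nu')+\log\nu'[\rme^\phi].
\end{equation}
Under $\nu^{\otimes2}$, the overlap has mean $\|m_\nu\|^2$ and variance $N^{-2}(\|\chi_\nu\|_{\rm F}^2+2m_\nu^T\chi_\nu m_\nu)$. Hence pure states satisfy
\begin{equation}\label{e:pure2}
F(\nu)\to f,\qquad\|m_\nu\|^2\to q,\qquad N^{-1}\|\chi_\nu\|_{\rm F}\to0 .
\end{equation}

We first show that $T$ bounds the free energy of any measure with small covariance. The idea of using many replicas to make such a bound uniform in the magnetization is due to Subag \cite{Subag} and to Chen, Panchenko and Subag \cite{CPS}.

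\begin{lem}\label{l:upper}
Almost surely, for every $n\ge2$, all sufficiently large $N$ and all $\nu$,
\[
F(\nu)\le T(m_\nu)+K\frac{\log n}n+Kn\frac{\|\chi_\nu\|_{\rm F}}N,
\]
where $K$ depends only on $\beta$. In particular, the magnetizations of a sequence of pure states are maximizing.
\end{lem}

\begin{proof}
Let $\mathcal N:=\{j/n:j\in\mathbb Z,\,|j|<n\}^N$. For $p\in\mathcal N$, let $\pi_p$ be the product measure on $\Sigma_N$ with mean $p$, and let $S:=\sum_{l=1}^n(\sigma^l-p)(\sigma^l-p)^T$. For fixed spins, the variable
\[
\phi:=\frac\beta2\Tr WS-\frac{\beta^2}{4N}\|S\|_{\rm F}^2
\]
satisfies $\E\rme^\phi=1$. By Markov's inequality and the Borel-Cantelli lemma, we have $\pi_p^{\otimes n}[\rme^\phi]\le(4n)^N$ for all large $N$ and all $p\in\mathcal N$.

Given $\nu$, write $m=m_\nu$ and $\chi=\chi_\nu$, and choose $p\in\mathcal N$ with $|m_i-p_i|\le1/n$ for all $i$. Put $\chi_p:=\chi+(m-p)(m-p)^T$. We apply \eqref{e:DV} to $\nu^{\otimes n}$ and $\pi_p^{\otimes n}$, and divide by $nN$:
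\[
\frac\beta{2N}\Tr W\chi_p-\frac1N\KL(\nu\,|\,\pi_p)\le\frac{\beta^2}4\nu\big[\|\sigma-p\|^4\big]+\frac{\beta^2n}{4N^2}\|\chi_p\|_{\rm F}^2+\frac{\log(4n)}n .
\]
The relative entropy between two signs with means $m_i$ and $p_i$ is at most $(m_i-p_i)^2/(1-p_i^2)\le1/n$. Therefore
\[
\KL(\nu\,|\,\pi_p)\le\KL(\nu\,|\,{\rm unif})-\sum_iI(m_i)+N/n .
\]
The variable $\|\sigma-p\|^2=1-2\langle\sigma,p\rangle+\|p\|^2$ has mean $1-\|m\|^2+\|m-p\|^2$ and variance at most $4\|\chi\|_{\rm F}/N$. Finally, $\|\chi_p-\chi\|_1\le N/n^2$, $\|\chi\|_{\rm F}\le N$, and $\nu[\sigma^TW\sigma]=m^TWm+\Tr W\chi$. Combining these estimates gives the inequality. The last claim follows from \eqref{e:pure2}.
\end{proof}

We also need that the local fields are uniformly square integrable. For $L>0$, let $\phi_L(x):=x^21_{\{|x|>L\}}$.

\begin{lem}\label{l:UI}
Almost surely, for every sequence $\nu$ with $\KL(\nu\,|\,G_N)=o(N)$ and every $L\in\N$,
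\[
\limsup_{N\to\infty}\nu\Big[\frac1N\sum_i\phi_L\big((W\sigma)_i\big)\Big]\le K\rme^{-L^2/16}.
\]
\end{lem}

\begin{proof}
Fix $v\in\R^N$ and $\sigma\in\Sigma_N$. The Gaussian $v^TW\sigma$ has variance at most $2\sum_iv_i^2$. Tilting by its exponential shifts $W$ by $v\otimes\sigma+\sigma\otimes v$. This changes every value of $H_N$ by at most $\beta\sum_i|v_i|$. Summing over $\sigma$, we get
\[
\E\,G_N\big[\rme^{v^TW\sigma}\big]\le\exp\sum_i\big(v_i^2+2\beta|v_i|\big).
\]
Let the $v_i$ be independent centered Gaussians with variance $1/4$ for $i$ in a set $\mathcal J$, and zero otherwise. Integration over $v$ gives $\E\,G_N[\exp\frac18\sum_{i\in\mathcal J}(W\sigma)_i^2]\le K^{|\mathcal J|}$. Now $\rme^{\phi_L(x)/16}\le1+\rme^{-L^2/16}\rme^{x^2/8}$. Expanding the product over $i$, we obtain
\[
\E\,G_N\Big[\exp\frac1{16}\sum_i\phi_L\big((W\sigma)_i\big)\Big]\le\big(1+K\rme^{-L^2/16}\big)^N .
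\]
The claim follows from Markov's inequality, the Borel-Cantelli lemma and \eqref{e:DV}.
\end{proof}

For the rest of the paper, we fix a realization of the disorder for which all previous almost sure statements hold. We also fix a sequence of pure states $\nu$, and write $m=m_\nu$, $\chi=\chi_\nu$.

We use Eldan's stochastic localization \cite{Eldan}, in the formulation of El Alaoui and Montanari \cite{EM}. Under $\PP$, let $\sigma\sim\nu$ and $z\sim\gamma$ be independent. For $\tau>0$, let
\[
y:=\sqrt\tau\,\sigma+z .
\]
The conditional law $\nu_y$ of $\sigma$ given $y$ is proportional to $\rme^{\sqrt\tau\,y^T\sigma}\nu(\sigma)$. Its mean $m_y$ and its covariance $\chi_y$ satisfy the standard identities
\begin{equation}\label{e:SL}
\nabla_ym_y=\sqrt\tau\,\chi_y,\qquad\chi-\EE\chi_y=\EE(m_y-m)(m_y-m)^T,
\end{equation}
and $\frac{\rmd}{\rmd\tau}\EE\Tr\chi_y=-\EE\|\chi_y\|_{\rm F}^2$. Let $t\in(0,1)$ be rational. Since $0\le\Tr\chi_y\le N$, we can choose $\tau=\tau_N\in[t,t+N^{-1/2}]$ such that
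\begin{equation}\label{e:tau}
\EE\|\chi_y\|_{\rm F}^2\le N^{3/2}.
\end{equation}
With this choice, we define
\[
x_y:=h\mathbf 1+\sqrt\tau\,y+\beta Wm_y-\beta^2(1-\|m_y\|^2)\,m_y .
\]

\begin{prop}\label{p:channel}
For every rational $t\in(0,1)$,
\begin{equation}\label{e:TAPy}
\lim_{N\to\infty}\EE\|m_y-\tanh x_y\|^2=0 .
\end{equation}
Moreover,
\begin{equation}\label{e:close}
\lim_{t\downarrow0}\limsup_{N\to\infty}\EE\|m_y-m\|^2=0 .
\end{equation}
\end{prop}

\begin{proof}
We write $o_\PP(1)$ for terms that vanish in probability as $N\to\infty$ with $t$ fixed.

\emph{Step 1: $m_y$ satisfies the constraint $\|\cdot\|^2\ge q$ strictly.} By \eqref{e:SL} and \eqref{e:pure2}, both $\langle m_y-m,m\rangle$ and $\langle\sigma-m,m\rangle$ have second moment at most $N^{-2}m^T\chi m\to0$. Hence
\begin{equation}\label{e:Pyth}
\|m_y\|^2=q+\|m_y-m\|^2+o_\PP(1),
\end{equation}
and $\langle\sigma-m,y\rangle=\sqrt t(1-q)+o_\PP(1)$. We also have $\|y\|^2=1+t+o_\PP(1)$. Given $y$, the variable $\langle\sigma-m_y,y\rangle$ has second moment at most $\|y\|^2\|\chi_y\|_{\rm F}/N$, so it is $o_\PP(1)$ by \eqref{e:tau}. Thus $\langle m_y-m,y\rangle=\sqrt t(1-q)+o_\PP(1)$. With $b:=t(1-q)^2/2$, the Cauchy-Schwarz inequality and \eqref{e:Pyth} yield
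\begin{equation}\label{e:interior}
\PP\big(\|m_y\|^2\ge q+b\big)\to1 .
\end{equation}

\emph{Step 2: proof of \eqref{e:close}.} Let $N\mathcal I$ be the mutual information between $\sigma$ and $y$. The chain rule for the relative entropy gives
\begin{equation}\label{e:chain}
F(\nu)=\EE F(\nu_y)+\mathcal I,\qquad\frac1N\KL\big(\mathcal L(y)\,|\,\gamma\big)=\frac\tau2-\mathcal I .
\end{equation}
We apply Lemma~\ref{l:upper} to each $\nu_y$ and use \eqref{e:tau} and \eqref{e:pure2}. This gives
\begin{equation}\label{e:ET}
\EE T(m_y)\ge f-\mathcal I-o(1)\ge f-\frac t2-o(1).
\end{equation}
By Lemma~\ref{l:cons}(b), we have $T\le f+o(1)$ uniformly on $\{\|\cdot\|^2\ge q\}$. For the same reason, for each $\epsilon>0$ there is $\delta>0$ such that $T\le f-\delta$ on $\{\|\cdot\|^2\ge q+\epsilon\}$ for all large $N$. As $T$ is bounded, \eqref{e:interior} and \eqref{e:ET} imply
\[
\limsup_N\PP\big(\|m_y\|^2\ge q+\epsilon\big)\le\frac t{2\delta}.
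\]
Together with \eqref{e:Pyth}, this proves \eqref{e:close}.

\emph{Step 3: $m_y$ is an approximate maximizer in the field $y$.} Let
\[
T_y(p):=T(p)+\sqrt\tau\langle y,p\rangle,\qquad\Xi(y):=\max\big\{T_y(p):p\in[-1,1]^N,\ \|p\|^2\ge q\big\}.
\]
Replacing $\tau$ by $t$ in this definition changes $\EE\,\Xi(y)$ by $o(1)$. So \eqref{e:DV}, \eqref{e:chain} and Lemma~\ref{l:cons}(a) give
\[
\EE\,\Xi(y)\le\Big(\frac t2-\mathcal I\Big)+\Big(f+\frac t2\Big)+o(1).
\]
On the other hand, $\EE\langle y,m_y\rangle=\EE\langle y,\sigma\rangle=\sqrt\tau$. Hence \eqref{e:ET} gives the matching bound
\[
\EE\,T_y(m_y)\ge f+t-\mathcal I-o(1).
\]
The difference $\Xi(y)-T_y(m_y)$ is bounded in absolute value by $K(1+\|y\|)$, and it is nonnegative on the event in \eqref{e:interior}. It follows that
\begin{equation}\label{e:nearmax}
\Xi(y)-T_y(m_y)=o_\PP(1).
\end{equation}

\emph{Step 4: proof of \eqref{e:TAPy}.} Let $p:=\tanh x_y$ and $0<\theta\le b/4$. On the event in \eqref{e:interior}, the point $p_\theta:=m_y+\theta(p-m_y)$ satisfies $\|p_\theta\|^2\ge q$. With respect to $\langle\cdot,\cdot\rangle$, the polynomial part of $T_y$ has the gradient $x_y$ at $m_y$, and its Hessian $A(\cdot)$ is bounded on the cube. Using first the convexity of $I$, and then $I'(p_i)=(x_y)_i$ and $I''\ge1$, we obtain
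\begin{align*}
T_y(p_\theta)-T_y(m_y)&\ge\frac\theta N\sum_i\Big[(x_y)_i(p-m_y)_i-I(p_i)+I\big((m_y)_i\big)\Big]-K\theta^2\|p-m_y\|^2\\
&\ge\Big(\frac\theta2-K\theta^2\Big)\|p-m_y\|^2 .
\end{align*}
For a small fixed $\theta$, \eqref{e:nearmax} now shows that the bounded variable $\|p-m_y\|$ is $o_\PP(1)$.
\end{proof}

\section{Proofs of Theorem~\ref{t:chi} and Corollary~\ref{c:chi}}\label{s:pchi}

\begin{proof}[Proof of Theorem~\ref{t:chi}]
The sequence $m$ is maximizing by Lemma~\ref{l:upper}. We keep the notation of Section~\ref{s:channel} and abbreviate
\[
\bH:=\bH(m),\quad A:=A(m),\quad\Lambda:=\Lambda(m),\quad A_y:=A(m_y),\quad\Lambda_y:=\Lambda(\tanh x_y).
\]

\emph{Step 1: differentiation of the TAP equations.} By \eqref{e:SL}, the error $e(y):=m_y-\tanh x_y$ has the Jacobian
\[
\nabla e(y)=\sqrt\tau\,\big[(1-\Lambda_yA_y)\chi_y-\Lambda_y\big].
\]
Integration by parts in $z$, for fixed $\sigma$, gives $\EE\nabla e(y)=\EE[e(y)z^T]$. The coordinates of $z$ are orthonormal in $L^2(\PP)$. By Bessel's inequality and \eqref{e:TAPy},
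\[
\big\|\EE[e(y)z^T]\big\|_{\rm F}^2\le N\,\EE\|e(y)\|^2=o(N).
\]
As $\|\cdot\|_1\le\sqrt N\|\cdot\|_{\rm F}$, we obtain for fixed $t$ that
\begin{equation}\label{e:diff}
\frac1N\big\|\EE\big[(1-\Lambda_yA_y)\chi_y-\Lambda_y\big]\big\|_1\to0 .
\end{equation}

\emph{Step 2: removal of the channel.} By \eqref{e:H},
\begin{align*}
-\Lambda(\bH\chi+1)&=(1-\Lambda A)\chi-\Lambda\\
&=\EE\big[(1-\Lambda_yA_y)\chi_y-\Lambda_y\big]+(1-\Lambda A)(\chi-\EE\chi_y)\\
&\qquad+\EE[\Lambda_y-\Lambda]+\EE\big[(\Lambda_yA_y-\Lambda A)\chi_y\big].
\end{align*}
We bound the trace norms of the four terms, divided by $N$. Let
\[
d_y:=\|m_y-m\|+\|\tanh x_y-m\|\le4 .
\]
By Proposition~\ref{p:channel}, $\EE d_y\to0$ as $N\to\infty$ followed by $t\downarrow0$. The first term is controlled by \eqref{e:diff}. The second contributes at most $K\EE d_y^2$ by \eqref{e:SL}, and the third at most $2\EE d_y$.

For the fourth term, we write $\chi_y=\EE[\sigma(\sigma-m_y)^T\,|\,y]$ and use $\|vv'^T\|_1=N\|v\|\|v'\|$. Its contribution is thus at most
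\[
2\,\EE\big\|(\Lambda_yA_y-\Lambda A)\sigma\big\|\le2\,\EE\|A_y-A\|_{\rm op}+2\,\EE\big\|(\Lambda_y-\Lambda)A\sigma\big\| .
\]
Here $\|A_y-A\|_{\rm op}\le Kd_y$. The coordinates of $A\sigma-\beta W\sigma$ are bounded by $3\beta^2$. Distinguishing whether $|(W\sigma)_i|$ exceeds $L$ or not, we get
\[
\big\|(\Lambda_y-\Lambda)A\sigma\big\|\le K(1+L)\,d_y+\beta\Big(\frac1N\sum_i\phi_L\big((W\sigma)_i\big)\Big)^{1/2}.
\]
We now let $N\to\infty$, then $t\downarrow0$, and then $L\to\infty$. By Lemma~\ref{l:UI}, this proves \eqref{e:inverse}.

\emph{Step 3: inversion.} Fix $\eta\in(0,1]$. By Theorem~\ref{t:H}, for large $N$ the matrix $R:=(\eta-\bH)^{-1}$ is positive definite with $\|\eta R\|_{\rm op}\le2$. The matrix $R\Lambda^{-1}=1+R(A-\eta)$ is also bounded in operator norm. We multiply \eqref{e:inverse} by this matrix and use $R\bH=\eta R-1$. This gives
\begin{equation}\label{e:etaR}
\frac1N\big\|\chi-R-\eta R\chi\big\|_1\to0 .
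\end{equation}
The term $\eta R\chi$ is the part of the covariance that is carried by the nearly flat directions of $\bH$. We show that it is small by comparing traces. We have $N^{-1}\Tr\chi\to1-q$, and $N^{-1}\Tr R\to\int(\eta-x)^{-1}\rho(\rmd x)$ by Theorem~\ref{t:H}. So \eqref{e:etaR} and \eqref{e:sumrule} imply
\[
\limsup_N\frac1N\Tr(\eta R\chi)\le K\sqrt\eta .
\]
Since $\chi$ is positive semidefinite and $(\eta R)^2\le2\eta R$,
\[
\|\eta R\chi\|_1^2\le\|\eta R\chi^{1/2}\|_{\rm F}^2\,\|\chi^{1/2}\|_{\rm F}^2\le2N\Tr(\eta R\chi).
\]
Inserting this into \eqref{e:etaR} yields \eqref{e:resolvent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:chi}]
By Lidskii's inequality, the $1$-Wasserstein distance between $\esd(\chi)$ and $\esd((\eta-\bH)^{-1})$ is at most $N^{-1}\|\chi-(\eta-\bH)^{-1}\|_1$. By Theorem~\ref{t:H}, the second measure converges weakly to the image of $\rho$ under $x\mapsto(\eta-x)^{-1}$. As $\rho$ is concentrated on $(-\infty,0)$, this image converges weakly to $\hat\rho$ as $\eta\downarrow0$. So the first claim follows from \eqref{e:resolvent}.

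If \eqref{e:AT} holds with strict inequality, then $\supp\rho\subset(-\infty,-c_0]$ by Theorem~\ref{t:H}, and $\hat\rho$ has compact support. Otherwise $\Delta=0$, and \eqref{e:tail} follows by integrating the density in Lemma~\ref{l:rho} over $[-1/x,0]$. In this case, $\hat\rho$ has an infinite second moment. The second moment of $\esd(\chi)$ equals $\frac1N\sum_{i,j}\chi_{ij}^2$, so this quantity diverges by weak lower semicontinuity.
\end{proof}

\end{document}
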